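\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\numberwithin{lem}{section}
\numberwithin{rmk}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Hypergeometric Groups of Large Degree]{On Thin and Arithmetic Hypergeometric Groups of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In each degree $n$, finitely many hypergeometric groups are defined by products of cyclotomic polynomials. Fuchs, Meiri and Sarnak raised the problem of deciding whether the typical one is arithmetic or thin. We show that in the symplectic case neither behaviour has density one. For all large even $n$, more than $60\%$ of the groups are arithmetic, and a proportion bounded away from zero are thin. For large odd $n$, a positive proportion of the orthogonal groups are thin as well.

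The proof rests on two criteria valid in every degree. The first deduces thinness from an inequality for the zigzag function of the parameters, with an optimal constant. The second implies that a Zariski dense subgroup of $\Sp_n(\Z)$ has finite index if it contains a transvection and a non-trivial unipotent element whose largest Jordan block has odd size.
\end{abstract}
\maketitle

\section{Introduction}
Let $\alpha,\beta\in\Q^n$ with $\alpha_j-\beta_k\notin\Z$ for all $j,k$, and put $\vartheta=z\frac{d}{dz}$. The equation
\begin{equation}\label{equation}
\Big(\prod_{j=1}^n(\vartheta+\beta_j-1)-z\prod_{j=1}^n(\vartheta+\alpha_j)\Big)w=0
\end{equation}
is singular only at $0,1,\infty$. Its monodromy group is called a hypergeometric group, and it has explicit generators.

\begin{thm}[Levelt; see {\cite[Theorem 3.5]{BH89}}]
In a suitable basis, the monodromy group of \eqref{equation} is the group $\Gamma(f,g)$ generated by the companion matrices $A$ and $B$ of
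\[f(x)=\prod_{j=1}^n(x-e^{2\pi i\alpha_j})\quad\mbox{and}\quad g(x)=\prod_{j=1}^n(x-e^{2\pi i\beta_j}).\]
The local monodromies at $\infty,0,1$ are $A$, $B^{-1}$ and $C=A^{-1}B$.
\end{thm}

A {\it pair of degree $n$} will mean an ordered pair $(f,g)$ of coprime polynomials of degree $n$ which are products of cyclotomic polynomials $\Phi_d$. It is {\it primitive} if there is no $k\geq2$ for which both $f$ and $g$ are polynomials in $x^k$. For primitive pairs, Beukers and Heckman \cite[Theorems 5.3, 5.8, 6.5]{BH89} found the Zariski closure $\mathrm G$ of $\Gamma(f,g)\subset\GL_n(\Z)$:
\begin{itemize}
\item If $f(0)=g(0)$ (a {\it symplectic} pair), then $n$ is even, $f(0)=1$, and $\mathrm G=\Sp_\Omega$ for a non-degenerate rational alternating form $\Omega$.
\item If $f(0)=-g(0)$ (an {\it orthogonal} pair), then either $\Gamma(f,g)$ is finite, or $\mathrm G=\mathrm O_{\mathrm Q}$ for an indefinite non-degenerate rational quadratic form $\mathrm Q$.
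\end{itemize}
The group is {\it arithmetic} or {\it thin} according as its index in $\mathrm G(\Z)$ is finite or infinite. Sarnak \cite{Sa14} asked for which pairs each case occurs, and Fuchs, Meiri and Sarnak \cite[Section 1]{FMS14} raised the problem of which case is typical.

For symplectic pairs, Singh and Venkataramana \cite{SV14} proved arithmeticity when the leading coefficient of $f-g$ has absolute value at most $2$. Sahu \cite{Sah26} recently gave infinite arithmetic families outside this range. Brav and Thomas \cite{BT14} found the first thin examples, in degree four, and these were placed in families of discrete groups in \cite{FF21,Fi21}. Degrees four and six have been worked through case by case, largely by computer; see \cite{Si15,BDSS21,SS22,BDN25,BDN26,RTTW26}.

For orthogonal pairs, infinite thin families of signature $(n-1,1)$ appear in \cite{FMS14}, and infinite arithmetic families in \cite{Ve17}. Bajpai and Singh \cite{BS17}, whose article is our starting point, listed the $77$ cases of degree five and proved $23$ of them arithmetic. Bajpai and Nitsche \cite{BN22} proved $21$ of the cases left open to be thin.

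In all these works, the thin examples have real rank one or degree at most six. Our main result concerns the set of all pairs of a given large degree.

\begin{thm}\label{main}
There is a constant $c>0$ such that the following hold for all sufficiently large $n$.
\begin{itemize}
\item[(a)] If $n$ is even, more than $3/5$ of the symplectic pairs of degree $n$ are primitive and give arithmetic groups.
\item[(b)] If $n$ is even, a proportion at least $c$ of the symplectic pairs of degree $n$ are primitive and give thin groups.
\item[(c)] If $n$ is odd, a proportion at least $c$ of the pairs of degree $n$ (all of which are orthogonal) are primitive and give thin groups.
\end{itemize}
\end{thm}

Theorem \ref{main} follows from two criteria which can be read off from the parameters. The first uses the function
\[Z(\theta)=\sum_{j=1}^n\big(\{\theta-\beta_j\}-\{\theta-\alpha_j\}\big),\]
where $\{\cdot\}$ is the fractional part. This is the odd step function of period $1$ which rises by $1$ at each $\alpha_j$ and falls by $1$ at each $\beta_j$; we ignore its values at the jumps. It is a centred form of the {\it zigzag function} that computes the Hodge numbers of \eqref{equation} (see \cite{RRV22}). Let $Z_{\min}$ and $Z_{\max}$ be its extreme values on $(0,\frac12)$.

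\begin{thm}\label{thin}
Let $(f,g)$ be a pair of degree $n\geq4$ such that
\[Z_{\min}\geq1\quad\mbox{and}\quad Z_{\max}\leq3Z_{\min}.\]
Then the pair is primitive, $\Gamma(f,g)$ is the free product $\la A\ra*\la C\ra$, and $\Gamma(f,g)$ is thin.
\end{thm}

The bound $3Z_{\min}$ cannot be replaced by $3Z_{\min}+1$ (Remark \ref{sharp}). For the second criterion, call the roots of largest multiplicity of a polynomial its {\it top roots}.

\begin{thm}\label{arithmetic}
Let $(f,g)$ be a primitive symplectic pair of degree $n\geq4$, and suppose that the top roots of $f$ have multiplicity $m\geq2$. Then $\Gamma(f,g)$ is arithmetic in each of the following cases:
\begin{itemize}
\item[(i)] $m$ is odd;
\item[(ii)] there is an integer $k$ with $\zeta^{2k}=-1$ for every top root $\zeta$ of $f$;
\item[(iii)] $g$ has a single top root $\eta\in\{1,-1\}$, and $\eta\zeta$ has odd order for every top root $\zeta$ of $f$.
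\end{itemize}
The same holds with $f$ and $g$ interchanged.
\end{thm}

No bound on the coefficients is required. Theorem \ref{arithmetic} is a consequence of a general result, which applies for instance to every Zariski dense symplectic monodromy group containing a Picard--Lefschetz transvection.

\begin{thm}\label{general}
Let $\Omega$ be a non-degenerate alternating form on $\Q^n$, $n\geq4$. Let $\Gamma\subset\Sp_\Omega(\Z)$ be Zariski dense and contain a transvection with direction $v\in\Z^n$. Suppose that there is a polynomial $w\in\Q^n[t]$ with $w(\Z)\subset\Gamma v$, whose leading coefficient lies in $v^\perp\setminus\Q v$. Then $\Gamma$ has finite index in $\Sp_\Omega(\Z)$.

In particular, $\Gamma$ has finite index if, besides the transvection, it contains a unipotent element whose largest Jordan block has odd size $m\geq3$.
\end{thm}

In some natural families the two criteria leave no gap.

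\begin{cor}\label{cy}
Let $d\in\{3,4\}$, and let $a,m\geq0$ be such that $n=a+2m\geq4$ is even. The group $\Gamma\big((x-1)^n,(x+1)^a\Phi_d^m\big)$ is thin if $m\leq a$, and arithmetic if $m>a$.
\end{cor}

For $d=3$, this is the group which mirror symmetry attaches to the Calabi--Yau complete intersection of $a$ quadrics and $m$ cubics in $\mathbb P^{2a+3m-1}$.

We do not obtain a complete classification, nor the limiting proportions in Theorem \ref{main}. We also leave open whether a positive proportion of the orthogonal groups are arithmetic, and whether (c) holds for orthogonal pairs of even degree.

\section{Tables}
We list some families covered by the two criteria. In each row, $(f,g)$ is assumed to be a pair of degree $n\geq4$.

{\renewcommand{\arraystretch}{1.6}
\begin{table}[h]
\small
\caption{Families whose thinness follows from Theorem \ref{thin}.}
\centering
\begin{tabular}{|c|c|c|c|c|}
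\hline
No. & $f$ & $g$ & Conditions & $Z$ on $(0,\frac12)$ lies in\\ \hline
1 & $\Phi_1^n$ & $\Phi_2^a\,g_0$ & $n\leq3a$ & $[\frac a2,\frac n2]$\\ \hline
2 & $\Phi_1^a\Phi_6^m$ & $\Phi_2^a\Phi_3^m$ & $m\leq a$ & $[\frac a2,\frac a2+m]$\\ \hline
3 & $\Phi_1^a\,f_0$ & $\Phi_2^a\,g_0$ & $k=\deg f_0$, $a\geq\max(2k,4)$ & $[\frac{a-k}2,\frac{a+k}2]$\\ \hline
\end{tabular}
\end{table}}

{\renewcommand{\arraystretch}{1.6}
\begin{table}[h]
\small
\caption{Families whose arithmeticity follows from Theorem \ref{arithmetic}. Here $a$ is even and $m>a$.}
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
No. & $f$ & $g$ & Conditions & Case\\ \hline
4 & $\Phi_1^a\Phi_6^m$ & $\Phi_2^a\Phi_3^m$ & $m$ odd & (i)\\ \hline
5 & $\Phi_1^n$ & $\Phi_2^a\Phi_d^m$ & $4\mid d$, $m\geq2$ & (ii)\\ \hline
6 & $\Phi_1^n$ & $\Phi_2^a\Phi_d^m$ & $d\geq3$ odd, $m\geq2$ & (iii)\\ \hline
\end{tabular}
\end{table}}

Corollary \ref{cy} follows from rows 1, 5 and 6.

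\begin{rmk}\label{sharp}
In row 4, take any even $a\geq2$ and $m=a+1$. Then $Z_{\min}=a/2$ and $Z_{\max}=3Z_{\min}+1$, and the group is arithmetic.
\end{rmk}

\begin{rmk}
In low degree the criteria recover several results found by computer. Theorem \ref{thin} covers Cases 48--51, 60 and 62 of \cite[Table 6]{BS17}, which were proved thin in \cite{BN22}. Theorem \ref{arithmetic} covers, among others, the groups A-15, A-16, C-29, C-30, C-60 and C-61 of \cite{BDN26}.
\end{rmk}

\section{Proof of Theorem \ref{thin}}\label{sec-thin}
\subsection*{Strategy} We cut the graph of $Z$ into horizontal layers. This factors $(f,g)$ into pairs of real polynomials, each of which defines a group preserving a Lorentzian form. In coordinates adapted to the factorization, $A$ and $B$ are block triangular, as in the series connection of linear systems. We then play ping-pong on the product of the light cones. Ping-pong on cones was introduced into this subject in \cite{BT14}, and we use a reversing involution as in \cite{BDN25,BN22}.

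\subsection*{Notation} Let $f,g$ be coprime monic real polynomials of degree $n$, whose roots are roots of unity, with $g(0)=1$. Let $V$ be the space of real polynomials of degree less than $n$. For $p\in V$, let $\lambda(p)$ be the coefficient of $x^{n-1}$, and let $\iota p=x^{n-1}p(1/x)$. Then
\[Ap=xp-\lambda(p)f,\qquad Bp=xp-\lambda(p)g,\]
and, expanding at infinity,
\begin{equation}\label{expansion}
p/f=\sum_{k\geq1}\lambda(A^{k-1}p)\,x^{-k}.
\end{equation}
Since $x^nf(1/x)=f(x)/f(0)$, we have $\iota A\iota=A^{-1}$. Likewise $\iota B\iota=B^{-1}$.

Put $u=g-f$ and $v=\iota u=(g-f(0)f)/x$. Then $Av=u$. As $u$ is a unit modulo $f$, the vector $v$ is cyclic for $A$. Writing $u\lambda$ for the map $p\mapsto\lambda(p)u$, we have
\[A-B=u\lambda,\qquad C=1-v\lambda,\qquad\lambda(v)=1-f(0).\]
If $f(0)=1$, then $C$ is a transvection, and we let $e$ range over $\Z$. If $f(0)=-1$, then $C$ has order two, and we let $e$ range over $\{0,1\}$. In both cases
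\begin{equation}\label{powers}
AC^e=A-e\,u\lambda,\qquad\iota C^e=\iota-e\,u\lambda.
\end{equation}
Finally, $\kappa=\iota A=A^{-1}\iota$ is an involution, with $\kappa A\kappa=A^{-1}$, $\kappa C\kappa=C^{-1}$ and $\kappa v=v$.

\subsection{A single layer}
\begin{lem}\label{layer}
Suppose that $Z$ takes only values in $\{\frac12,\frac32\}$ on $(0,\frac12)$. Then there is an open convex cone $\K\subset V$ containing $u$, on which $\lambda>0$, and which is preserved by $A$, $-B$, $\iota$ and $u\lambda-\iota$.
\end{lem}

\begin{proof}
The jump of $Z$ at $0$ is $1$ or $3$. Hence $f(1)=0$ and $f(0)=-1$. We have $\lambda(\kappa p)=(Ap)(0)=\lambda(p)$, so the numbers $c_k=\lambda(A^kv)$ satisfy $c_{-k}=c_k$ and $c_0=2$. Therefore
\[Q\big(\phi(A)v,\psi(A)v\big)=\lambda\big(\phi(A^{-1})\psi(A)v\big)\qquad(\phi,\psi\in\mathbb R[x])\]
defines a symmetric bilinear form, invariant under $A$ and $\kappa$. It is non-degenerate by \eqref{expansion}. Since $Q(v,\cdot)=\lambda$ and $Q(v,v)=2$, the map $C$ is the $Q$-reflection in $v$.

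By \eqref{expansion}, $R(y)=g(1/y)/f(1/y)$ equals $1+\sum_{k\geq1}c_ky^k$ for $|y|<1$. The function $\operatorname{Im}\log R$ is bounded and harmonic in the disc, with boundary value $\pi Z(\theta)$ at $e^{2\pi i\theta}$. For $\big(\frac{1+y}{1-y}\big)^2$, the corresponding boundary value is $\pi$ on the upper half circle and $-\pi$ on the lower. So $H=\big(\frac{1-y}{1+y}\big)^2R$ satisfies $|\arg H|\leq\pi/2$. By Herglotz's theorem,
\[H(y)=1+2\sum_{k\geq1}y^k\int\zeta^k\,d\mu(\zeta)\]
for a probability measure $\mu$ on the unit circle, invariant under conjugation. Add the identity $(y-2+y^{-1})R(y)=(y+2+y^{-1})H(y)$ to its image under $y\mapsto y^{-1}$, and compare coefficients. This gives
\begin{equation}\label{second}
c_{k+1}-2c_k+c_{k-1}=2\int\zeta^k|1+\zeta|^2\,d\mu(\zeta)\qquad(k\in\Z).
\end{equation}
For $p=(A-1)\phi(A)v$, it follows that
\[Q(p,p)=-2\int|\phi(\zeta)|^2|1+\zeta|^2\,d\mu(\zeta)\leq0.\]
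As $(A-1)V$ is a hyperplane, $Q$ has signature $(1,n-1)$.

Let $\K=\{p:Q(p,p)>0,\ \lambda(p)>0\}$, the half of the open light cone which contains $v$. The isometries $\kappa$ and $-C$ fix $v$, so they preserve $\K$. So does $A$, because $\lambda(Av)=c_1\geq2$ by \eqref{second} with $k=0$. Hence $u=Av\in\K$, and $\K$ is preserved by $-B=A(-C)$, by $\iota=\kappa A^{-1}$ and by $u\lambda-\iota=\iota(-C)$.
\end{proof}

\subsection{The product of the layers}
Now let $(f,g)$ be as in Theorem \ref{thin}. Then $1$ is a root of $f$, so $g(0)=1$. The number $M=2Z_{\min}$ is an integer, $M\geq2$, and $Z-M/2$ takes values in $\{0,1,\ldots,M\}$ on $(0,\frac12)$.

For $1\leq i\leq M$, let $Z_i$ be the odd function of period $1$ which, on $(0,\frac12)$, equals $\frac32$ where $Z\geq M/2+i$ and $\frac12$ elsewhere. Then $Z=\sum Z_i$. The upward and downward jumps of $Z_i$ define coprime monic real polynomials $f_i,g_i$ of equal degree, with zigzag function $Z_i$, and with $f_i(0)=-1$ and $g_i(0)=1$. No two of the $Z_i$ jump in opposite directions at the same point. Therefore $f=\prod f_i$ and $g=\prod g_i$. We attach the index $i$ to the objects associated with $(f_i,g_i)$.

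Put $E_i=f_1\cdots f_{i-1}\,g_{i+1}\cdots g_M$. The map
\[V_1\oplus\cdots\oplus V_M\to V,\qquad(p_i)\mapsto p=\sum E_ip_i,\]
is injective: reduce modulo $f_1$, divide by $f_1$, and repeat. By dimension it is an isomorphism. Since $E_if_i=E_{i+1}g_{i+1}$, we have the telescoping sums
\[u=\sum_jE_ju_j,\qquad E_if_i-f=\sum_{j>i}E_ju_j,\qquad g-E_ig_i=\sum_{j<i}E_ju_j.\]
In these coordinates we thus have $u=(u_i)$, $\lambda(p)=\sum\lambda_i(p_i)$, and
\begin{gather}
(Ap)_i=A_ip_i+u_i\sum_{j<i}\lambda_j(p_j),\qquad(-Bp)_i=-B_ip_i+u_i\sum_{j>i}\lambda_j(p_j),\label{cascade}\\
(\iota p)_i=(-1)^{i-1}\iota_ip_i.\label{signs}
\end{gather}

Let $\K=\K_1\times\cdots\times\K_M$, with the cones of Lemma \ref{layer}. This convex cone contains $u$, and $\lambda>0$ on it. By \eqref{cascade}, $A$ and $-B$ map $\K$ into itself. So do both maps $u\lambda\pm\iota$, because the $i$-th component of $\lambda(p)u\pm\iota p$ has the form
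\[u_i\sum_{j\neq i}\lambda_j(p_j)+(u_i\lambda_i\pm\iota_i)p_i.\]

\subsection{Ping-pong}
Put $X_+=\K\cup(-\K)$ and $X_-=\kappa X_+$. We have
\[\kappa\K=\iota A\K\subset\iota\K=\K_1\times(-\K_2)\times\K_3\times\cdots\]
by \eqref{signs}. As $M\geq2$, the sets $X_+$ and $X_-$ are disjoint.

By \eqref{powers}, $AC^e=A+|e|u\lambda$ if $e\leq0$, and $-AC^e=-B+(e-1)u\lambda$ if $e\geq1$. If $e\neq0$, then $\iota C^e$ is, up to sign, one of the maps $|e|u\lambda\pm\iota$. Since $A^{-1}=\kappa\iota$, we get
\[AC^eX_+\subset X_+\quad\mbox{for all }e,\qquad A^{-1}C^eX_+\subset X_-\quad\mbox{for }e\neq0.\]
Conjugation by $\kappa$ gives
\[A^{-1}C^eX_-\subset X_-\quad\mbox{for all }e,\qquad AC^eX_-\subset X_+\quad\mbox{for }e\neq0.\]
Hence a word $A^{k_1}C^{e_1}\cdots A^{k_r}C^{e_r}$, with $r\geq1$ and all exponents non-zero, maps $X_+\cup X_-$ into one of the two sets. It is therefore not the identity. Every element of $\la A\ra*\la C\ra$ is conjugate to such a word or to an element of a factor. This proves that $\Gamma(f,g)=\la A\ra*\la C\ra$. Moreover $A$ has infinite order, since $(x-1)^2$ divides $f$.

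The function $Z$ is positive on $(0,\frac12)$ and negative just to the left of $0$. So it has no period $1/k$ with $k\geq2$, and the pair is primitive. Thus $\mathrm G$ is a symplectic group or an indefinite orthogonal group in $n\geq4$ variables. By \cite{BoSe73}, the virtual cohomological dimension of $\mathrm G(\Z)$ is the dimension of the symmetric space minus the $\Q$-rank, which is at least $2$. The virtually free group $\Gamma(f,g)$ therefore has infinite index. \qed

\section{Proof of Theorem \ref{general}}
\subsection*{Strategy} We use the following criterion, which Bajpai, Dona and Nitsche \cite[Lemma 1]{BDN26} derived from \cite[Theorem 1.2]{SV14}: {\it for $n\geq4$, a Zariski dense subgroup of $\Sp_\Omega(\Z)$ has finite index if it contains two transvections whose directions are linearly independent and orthogonal.}

To find such directions, we run a Euclidean algorithm on the polynomial $\Omega(w(t),v)$, using powers of the transvection whose exponents are polynomials in $t$. The exponents must take integer values, so each division requires the solution of a congruence. We solve it by Chebotarev's theorem, after removing the local obstructions by steps which do not change the degree.

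\subsection*{Notation} In this section $V=\Q^n$, and we write $\la\cdot,\cdot\ra$ for $\Omega$. After replacing the transvection by a power and rescaling $\Omega$, we may assume that $\Omega$ is integral on $\Z^n$ and that $\Gamma$ contains
\[T_u:y\mapsto y+\la y,u\ra u\qquad\mbox{for every }u\in\Delta:=\Gamma v.\]
The set $\Delta$ is Zariski dense in $V$.

By strong approximation \cite{We84,No87}, the closure of $\Gamma$ in $\prod_p\Sp_\Omega(\Z_p)$ contains an open subgroup $K=\prod_pK_p$. The orbit $\Delta_p=K_pv$ is open in $\Q_p^n$. For $p$ outside a finite set $S_0$, it consists of all primitive vectors of $\Z_p^n$. We call $\xi\in V$ {\it locally soluble} if, for every $p$, the set $\Delta_p$ contains a vector orthogonal to both $\xi$ and $v$. For $p\notin S_0$ this condition always holds, as $n\geq4$.

Rational functions of $t$ are expanded at infinity, $[\,\cdot\,]_+$ denotes the polynomial part, and $\deg0=-\infty$. We call $(w,u)\in V[t]\times\Delta$ {\it admissible} if $w(t)\in\Delta$ for all $t$ in some arithmetic progression $\mathcal A=t_0+M\Z$, and
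\[\deg(w\bmod\Q u)>\deg\la w,u\ra.\]
Its {\it height} is $\deg\la w,u\ra$. By hypothesis an admissible pair exists. The group $\Gamma$ acts on admissible pairs and preserves heights, so we can always arrange that $u=v$.

For an admissible pair $(w,v)$ with $h=\la w,v\ra\neq0$, we write
\[x=w/h=P+\rho,\qquad P=[x]_+,\qquad D=\deg(P\bmod\Q v).\]
Then $\la P,v\ra=1$, $\la\rho,v\ra=0$ and $D\geq1$. The coefficient $p_D$ of $t^D$ in $P$ lies in $v^\perp\setminus\Q v$. In particular,
\begin{equation}\label{plane}
p_D\notin\Q u+\Q v\qquad\mbox{whenever }\la v,u\ra\neq0.
\end{equation}

\subsection{The division step}
\begin{lem}\label{move}
Let $(w,v)$ be admissible on $\mathcal A$, with $h\neq0$. Let $u\in\Delta$ with $s=\la v,u\ra\neq0$, let $t_1\in\mathcal A$, and let $\tau\in\la P(t_1),u\ra+s\Z$. Put
\[e=\frac{\tau-\la P,u\ra}{s},\qquad\sigma=\la\rho,u\ra,\qquad w'=w+ehv.\]
Then $(w',u)$ is admissible on a progression containing $t_1$, and $\la w',u\ra=h(\tau+\sigma)$. Its height equals $\deg h$ if $\tau\neq0$, and is smaller if $\tau=0$.
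\end{lem}

\begin{proof}
We have $e\in\Q[t]$ and $e(t_1)\in\Z$. So $e$ takes integer values on a subprogression of $\mathcal A$ through $t_1$, and there $w'(t)=T_v^{e(t)}w(t)\in\Delta$. The formula for $\la w',u\ra$ is immediate, and $\deg\sigma<0$. By \eqref{plane}, the degree of $w'$ modulo $\Q u+\Q v$ is $\deg h+D$, which exceeds the height.
\end{proof}

\subsection{Solving the congruence}
The next lemma shows when we may take $\tau=0$.

\begin{lem}\label{congruence}
Let $(w,v)$ be admissible on $\mathcal A=t_0+M\Z$, with $h\neq0$, and suppose that $P(t_0)$ is locally soluble. Then there exist $u\in\Delta$ and $t_1\in\mathcal A$ such that $\la v,u\ra\neq0$ and $\la P(t_1),u\ra\in\la v,u\ra\Z$.
\end{lem}

\begin{proof}
By Zariski density, $\Delta$ contains a basis $v_1=v,v_2,\ldots,v_n$ of $V$ with $\la v_i,v_j\ra\neq0$ for $i\neq j$. Let $S\supset S_0$ be a non-empty finite set of primes containing all those which divide $M$, the denominators of $P$, the numbers $\la v_i,v_j\ra$ with $i\neq j$, or $\det(\la v_i,v_j\ra)$. Put $\varpi=\prod_{p\in S}p$ and $E=D!$.

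\smallskip
{\it Step 1: conditions at $S$.} The linear form $\la v,\cdot\ra$ is non-zero on $P(t_0)^\perp$, and it vanishes at some point of the open subset $\Delta_p\cap P(t_0)^\perp$. So it takes all sufficiently small values on this subset. Hence, if $c$ is a high power of $\varpi$, the open set
\[U_p=\{y\in\Delta_p:\ \la P(t_0),y\ra\in c\Z_p,\ \la v,y\ra\in c(\Z_p^\times)^E\}\]
is non-empty for every $p\in S$.

For $\gamma\in\Sp_\Omega$ and $3\leq j\leq n$, put
\[a_i=\la v,\gamma v_i\ra,\qquad\delta_j=a_1\la v_2,v_j\ra-a_2\la v_1,v_j\ra,\qquad z=a_2\gamma v_1-a_1\gamma v_2\in v^\perp.\]
The $\delta_j$ are non-zero regular functions of $\gamma$. So is $\la p_D,z\ra$: it is a non-zero bilinear form in $(\gamma v_1,\gamma v_2)$, and this pair ranges over all pairs of vectors with product $\la v_1,v_2\ra$. The conditions
\[\gamma_pv\in U_p,\qquad\delta_j(\gamma_p)\neq0\quad(3\leq j\leq n),\qquad\la p_D,z(\gamma_p)\ra\neq0\]
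therefore define a non-empty open subset $\mathcal U$ of $\prod_{p\in S}K_p$. Choose $\gamma\in\Gamma$ with image in $\mathcal U$.

\smallskip
{\it Step 2: we may assume that no prime outside $S$ divides both $a_1$ and $a_2$.} By the choice of $S$, no such prime divides all of $a_1,\ldots,a_n$. Suppose that none divides all of $a_1,\ldots,a_j$, where $j\geq3$. Replace $\gamma$ by $\gamma T_{v_j}^k$, with $k$ divisible by so high a power of $\varpi$ that we remain in $\mathcal U$. This changes $a_i$ to $a_i+k\la v_i,v_j\ra a_j$ and fixes $\delta_j$. A common prime factor $p\notin S$ of the new $a_1,\ldots,a_{j-1}$ must divide $\delta_j\neq0$, and it cannot divide $a_j$. For each of these finitely many $p$, we choose $k$ modulo $p$ so that $p$ does not divide the new $a_1$. Descending induction on $j$ proves the claim.

\smallskip
{\it Step 3: a prime value.} Write $u_i=\gamma v_i$, $a=a_1$, $b=a_2$ and $q=\la u_1,u_2\ra$, so that $z=bu_1-au_2$. The polynomial $F=\la P,z\ra\in\Z[1/\varpi][t]$ has degree $D$. Let $L$ be its splitting field; its degree divides $E$.

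Replacing $u_2$ by $T_{u_1}^{-k}u_2=u_2+kqu_1$ fixes $z$ and $q$, and changes $b$ to $b+kqa$. By Step 2, we may thus assume that $b\neq0$, and that every prime outside $S$ which divides $b$ is unramified in $L$ and prime to $a$. For a large fixed $N$ and $k\in\Z$, put
\[u=T_{u_2}^{k\varpi^N}u_1=u_1+k\varpi^Nq\,u_2\in\Delta.\]
Then $u\in U_p$ for all $p\in S$, and
\[\la v,u\ra=c(a_0+kr),\qquad a_0=a/c,\qquad r=\varpi^Nqb/c,\]
where $a_0$ and $r$ are coprime integers.

The field $L_0=L\cap\Q(e^{2\pi i/r})$ is unramified outside $S$. So it lies in $\Q(e^{2\pi i/r_S})$, where $r_S$ is the $S$-part of $r$. Its degree divides $E$, and $a_0$ is an $E$-th power modulo $r_S$ because $u_1\in U_p$ for $p\in S$. Hence the class of $a_0$ acts trivially on $L_0$. By Chebotarev's theorem, infinitely many primes $\ell\equiv a_0\pmod r$ split completely in $L$. Take a large one, so that $\ell\nmid b\varpi$ and $F$ has a root modulo $\ell$. Choose $k$ with $\la v,u\ra=c\ell$.

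\smallskip
{\it Step 4: the choice of $t_1$.} We have $bu=z+c\ell u_2$, so $b\la P(t),u\ra\equiv F(t)\pmod\ell$ for $t\in\Z$. Let $t_1$ be a root of $F$ modulo $\ell$ which is congruent to $t_0$ modulo a high power of $\varpi$. Then $t_1\in\mathcal A$. The number $\la P(t_1),u\ra$ lies in $\ell\Z_\ell$, in $c\Z_p$ for $p\in S$, and in $\Z_p$ for all other $p$. It therefore lies in $c\ell\Z$.
\end{proof}

\subsection{Removing the local obstructions}
\begin{lem}\label{local}
Suppose that the least height $d$ of an admissible pair is positive. Then there are an admissible pair $(w,v)$ of height $d$, and a point $t_0$ of its progression, such that $P(t_0)$ is locally soluble.
\end{lem}

\begin{proof}
For a pair $(w,v)$ of height $d$ we have $\rho\neq0$. Indeed, if $w=hP$, the greatest common divisor of the coordinates of $w(t)$ would be unbounded on $\mathcal A$, whereas it is constant on $\Delta$. Put
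\[\nu=-\deg\rho,\qquad\bar\nu=-\deg(\rho\bmod\Q v),\]
so that $\nu$ is finite and $1\leq\nu\leq\bar\nu\leq\infty$. Among the admissible pairs of height $d$, choose one with $\bar\nu$ least.

\smallskip
{\it Step 1: $\bar\nu\leq D$.} Choose $u\in\Delta$ with $s=\la v,u\ra\neq0$ and $\deg\la\rho,u\ra=-\nu$. Apply Lemma \ref{move} with some $\tau\neq0$. The new pair has height $d$, and
\begin{equation}\label{newx}
x'=\frac{w'}{\la w',u\ra}=\frac{x+ev}{\tau+\sigma}\equiv\sum_{i\geq0}\frac{(-\sigma)^ix}{\tau^{i+1}}\pmod{\Q u+\Q v}.
\end{equation}
By \eqref{plane}, the $i$-th term has degree exactly $D-i\nu$ modulo $\Q u+\Q v$. Let $j$ be the least integer with $j\nu>D$. The coefficient of $t^{D-j\nu}$ in \eqref{newx} is then a polynomial in $1/\tau$ of degree $j+1$. Infinitely many values of $\tau$ are allowed, so we can make this coefficient non-zero. Minimality gives $\bar\nu\leq j\nu-D\leq\nu$. Hence $\bar\nu=\nu$ and $D=(j-1)\nu$. Since $D\geq1$, we get $\bar\nu\leq D$.

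\smallskip
{\it Step 2: a second division step.} We return to the pair $(w,v)$. Let $t_0\in\mathcal A$, and apply Lemma \ref{move} with $t_1=t_0$ and $\tau=\la P(t_0),u\ra$, for any $u\in\Delta$ with $s\tau\neq0$. By \eqref{newx}, the polynomial $P'=[x']_+$ satisfies
\begin{equation}\label{limit}
sP'(t_0)=sY(u)-\Psi(u)v,
\end{equation}
where
\[Y(u)=\Big[\frac{x}{\tau+\sigma}\Big]_+(t_0),\qquad\Psi(u)=\Big[\frac{\la P-P(t_0),u\ra}{\tau+\sigma}\Big]_+(t_0).\]
These are rational functions of $u\in V$, regular wherever $\la P(t_0),u\ra\neq0$.

We claim that $t_0$ can be chosen so that $\Psi$ does not vanish identically on $v^\perp$. For a generic $z\in v^\perp$, the functions $F=\la P,z\ra$ and $\sigma=\la\rho,z\ra$ have degrees $D$ and $-\bar\nu$. By Step 1, $[F\sigma]_+\neq0$. Choose $t_0\in\mathcal A$ which is not a root of this polynomial. Along the line $u=z+yv$, the functions $\sigma$ and $\la P-P(t_0),u\ra=F-F(t_0)$ do not depend on $y$, while $\tau=F(t_0)+y$. So $\Psi$ is a polynomial in $1/\tau$ on this line, and its coefficient of $\tau^{-2}$ is $-[F\sigma]_+(t_0)\neq0$. The claim follows.

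\smallskip
{\it Step 3: the choice of $u$.} For $p\in S_0$, the set $\Delta_p\cap v^\perp$ is an open neighbourhood of $v$ in $v^\perp$. Choose $u_p$ in it with
\[u_p\notin\Q_pv,\qquad\la P(t_0),u_p\ra\neq0,\qquad\Psi(u_p)\neq0.\]
Take $\gamma\in\Gamma\cap K$ such that $u=\gamma v$ is close to $u_p$ for all $p\in S_0$, and $s\tau\neq0$. Then $s$ is $p$-adically small. By \eqref{limit}, the pair $(sP'(t_0),u)$ is close to the linearly independent pair $(-\Psi(u_p)v,u_p)$, whose orthogonal complement contains $v$. If the approximation is good enough, the orthogonal complement of $\{P'(t_0),u\}$ therefore meets the neighbourhood $\Delta_p$ of $v$. Since $\gamma$ preserves $\Delta_p$, the pair $(\gamma^{-1}w',v)$ has the required property.
\end{proof}

\subsection{Conclusion}
Let $d$ be the least height of an admissible pair. If $d>0$, then Lemmas \ref{local} and \ref{congruence} allow us to apply Lemma \ref{move} with $\tau=0$ to a pair of height $d$. This lowers the height, which is impossible. So there is an admissible pair $(w,v)$ for which $h$ is a constant integer.

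If $h=0$, then $v$ and $w(t)$ are orthogonal, and they are independent for all but finitely many $t\in\mathcal A$.

If $h\neq0$, then $w$ is non-constant modulo $\Q v$. Choose $t,t'\in\mathcal A$ such that $w(t)-w(t')$ lies in $h^2\Z^n$ but not in $\Q v$. As the form is alternating, $\la w(t),w(t')\ra=eh^2$ for an integer $e$. Then
\[\la T_v^ew(t),w(t')\ra=eh^2-eh^2=0.\]
These two vectors of $\Delta$ are distinct and have the same non-zero product with $v$, so they are independent.

In both cases the criterion quoted above shows that $\Gamma$ has finite index.

For the last assertion of the theorem, let $N$ be the logarithm of the unipotent element. After replacing $v$ by another vector of $\Delta$, we have $N^{m-1}v\neq0$, and then $N^{m-1}v\notin\Q v$ because $N$ is nilpotent. The bilinear form $\la N^{m-1}y,y'\ra$ is alternating for odd $m$, so $N^{m-1}v\in v^\perp$. We take $w(t)=\exp(tN)v$. \qed

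\section{Proof of Theorem \ref{arithmetic}}
We use the notation of Section \ref{sec-thin}, over $\Q$. The transvection $C$ has direction $v$. Since $Av=Bv=u$ is a unit modulo $f$ and modulo $g$, the vector $v$ is cyclic for both $A$ and $B$. Choose $r\geq1$ such that $A^r$ and $B^r$ are unipotent, and put
\[N=\log A^r,\qquad W=N^{m-1}V,\qquad b(y,y')=\Omega(N^{m-1}y,y').\]
The action of $A$ on $W$ is semisimple, and its eigenvalues are the top roots of $f$. As $W$ is a proper non-zero $A$-invariant subspace, we have $v\notin W$ and $N^{m-1}v\neq0$. The form $b$ is $A$-invariant, and it is symmetric when $m$ is even.

Case (i) is the last assertion of Theorem \ref{general}, applied to $A^r$. In the other cases we may therefore assume that $m$ is even.

In case (ii), take $w(t)=A^{k+rt}v$. Its leading coefficient is a non-zero multiple of $N^{m-1}A^kv\in W$. Since $A^{-k}=-A^k$ on $W$,
\[b(A^kv,v)=b(v,A^{-k}v)=b(A^{-k}v,v)=-b(A^kv,v).\]
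So this coefficient is orthogonal to $v$, and Theorem \ref{general} applies.

In case (iii), the substitution $x\mapsto-x$ replaces $(A,B)$ by a $\GL_n(\Z)$-conjugate of $(-A,-B)$, which does not affect arithmeticity. We may thus assume that $\eta=1$. Choose $k$ with $A^{2k+1}=1$ on $W$, and put $z=g/(x-1)$. Then $Bz=z$ and $Az=z+u$, so
\[v=z-A^{-1}z.\]
In particular $N^{m-1}z\neq0$. Since $1$ is the only top root of $g$, the leading coefficient of $B^{rt}v$ is a non-zero multiple of $z$. The leading coefficient of $w(t)=A^{k+rt}B^{rt}v$ is therefore a non-zero multiple of $N^{m-1}A^kz\in W$. It is orthogonal to $v$, because
\[b(A^kz,v)=b(A^kz,z)-b(A^{k+1}z,z)=b(A^kz,z)-b(A^{-k}z,z)=0.\]
Theorem \ref{general} applies again. \qed

\section{Proof of Theorem \ref{main}}
\subsection*{Strategy} Following Fristedt's method for random partitions \cite{Fr93}, we realize a uniformly random pair by conditioning independent multiplicities. We show that the conditioning is negligible for the factors $\Phi_d$ with $d$ small, and that the factors with $d$ large contribute little to $Z$. It then remains to estimate the probability of the hypotheses of Theorems \ref{thin} and \ref{arithmetic}.

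\subsection*{Notation} Write $f/g=\prod_d\Phi_d^{m_d}$ with $m_d\in\Z$. The degrees of $f$ and $g$ are
\[X=\sum_d\varphi(d)\max(m_d,0),\qquad Y=\sum_d\varphi(d)\max(-m_d,0).\]
When $X=Y$, we have $Z=\sum m_dz_d$, where
\[z_d(\theta)=\sum_{j\in(\Z/d\Z)^\times}\big(\tfrac12-\{\theta-j/d\}\big)=\sum_{k\mid d}\mu(d/k)\big(\tfrac12-\{k\theta\}\big)\]
and $\mu$ is the M\"obius function.

Let $\mathcal F_n$ be the set of symplectic pairs of degree $n$ if $n$ is even, and the set of all pairs of degree $n$ if $n$ is odd. Let $\mathcal R$ be the following condition: $m_1,m_2$ are even if $n$ is even, and $m_1,m_2$ are odd and of opposite signs if $n$ is odd. Then $\mathcal F_n=\mathcal R\cap\{X=Y=n\}$.

For $\e>0$, let the $m_d$ be independent random integers with
\[\PP(m_d=k)=\frac{1-r_d}{1+r_d}\,r_d^{|k|},\qquad r_d=e^{-\e\varphi(d)}.\]
Almost surely only finitely many are non-zero. Conditioning on $\mathcal F_n$ gives the uniform distribution on $\mathcal F_n$. For each fixed $j\geq1$,
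\begin{equation}\label{moments}
\EE|m_d|^j\ll(\e\varphi(d))^{-j}e^{-\e\varphi(d)/2}.
\end{equation}
We use that the number of $d$ with $\varphi(d)\leq y$ is asymptotic to a positive constant times $y$ \cite{Ba72}. We choose $\e$ so that
\[\EE X=\EE Y=\sum_d\frac{\varphi(d)}{2\sinh(\e\varphi(d))}=n.\]
Then $\e\asymp n^{-1/2}$ and $\PP(\mathcal R)\gg1$.

Put $J=\e^{-1/10}$. Write $X=X'+X''$ and $Y=Y'+Y''$, where $X',Y'$ collect the terms with $d\leq J$. Then $\EE X'=\EE Y'\leq\e^{-11/10}$. Below, $c$ denotes various positive absolute constants.

\subsection{The effect of the conditioning}
\begin{lem}\label{transfer}
We have $\PP(\mathcal F_n)\asymp\e^3$. Moreover, $\PP(\mathcal E\mid\mathcal F_n)=\PP(\mathcal E\mid\mathcal R)+o(1)$, uniformly over events $\mathcal E$ which depend only on $(m_d)_{d\leq J}$.
\end{lem}

\begin{proof}
We first prove a local limit theorem for $(X'',Y'')\in(2\Z)^2$. Both eigenvalues of its covariance matrix are $\asymp\e^{-3}$. The upper bound follows from \eqref{moments}. The lower bound comes from the $\asymp1/\e$ indices with $\frac12\leq\e\varphi(d)\leq1$. The sum of the third absolute moments of the summands is $O(\e^{-4})=o(\e^{-9/2})$, so Lyapunov's central limit theorem applies.

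Let $\psi(\xi,\eta)=\EE\exp\big(\pi i(\xi X''+\eta Y'')\big)$ for $|\xi|,|\eta|\leq\frac12$. By symmetry, we may assume that $|\eta|\leq|\xi|$. Let $\|\cdot\|$ be the distance to $\Z$. If $\e\varphi(d)\leq1$, then $\PP(m_d>0)\geq\frac14$, and the factor of $\psi$ with index $d$ has modulus at most
\[\PP(m_d\leq0)+\PP(m_d>0)\,\frac{1-r_d}{|1-r_de^{\pi i\xi\varphi(d)}|}\leq\exp\big(-c\,\|\xi\varphi(d)/2\|^2\big).\]
For $|\xi|\leq\e$, this gives $|\psi|\leq\exp(-c\e^{-3}\xi^2)$.

For $|\xi|>\e$, we claim that at least $\e^{-1/2}$ odd primes $p\leq1/\e$ satisfy $\|\xi(p-1)/2\|>1/100$. Suppose not, and call these primes exceptional. By Vinogradov's theorem \cite[Chapter 3]{Va97}, every large odd $N$ has $\gg N^2/\log^3N$ representations as a sum of three primes. So every odd $N\in[1/(2\e),1/\e]$ is a sum of three odd non-exceptional primes. Then $\|\xi j\|\leq3/100$ for all $j$ in a run of more than $1+1/(5\e)$ consecutive integers. This forces $|\xi|/(5\e)\leq6/100$, a contradiction. At most $J$ of the primes in the claim are $\leq J$. Hence $|\psi|\leq\exp(-c\e^{-1/2})$ for $|\xi|>\e$.

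In the Fourier inversion formula, the region $\max(|\xi|,|\eta|)\geq T\e^{3/2}$ thus contributes $O(\e^3e^{-cT^2})+o(\e^3)$. For fixed $T$, the central limit theorem handles the remaining region. It follows that
\[\PP(X''=x,\ Y''=y)=4\,\mathfrak g(x,y)+o(\e^3)\]
uniformly in even $x,y$, where $\mathfrak g$ is the Gaussian density with the same mean and covariance.

On $\mathcal R$, both $n-X'$ and $n-Y'$ are even. With probability $1-o(1)$ we have $X',Y'\leq\e^{-5/4}$, and then $(n-X',n-Y')$ is within $o(\e^{-3/2})$ of the mean of $(X'',Y'')$. Conditioning on $(m_d)_{d\leq J}$, we obtain
\[\PP(\mathcal E\cap\mathcal F_n)=4\max\mathfrak g\cdot\big(\PP(\mathcal E\cap\mathcal R)+o(1)\big).\]
As $\max\mathfrak g\asymp\e^3$, both assertions follow.
\end{proof}

\subsection{The factors with large index}
For a set $\mathcal D$ of positive integers, put $\Sigma(\mathcal D)=\sup_\theta|\sum_{d\in\mathcal D}m_dz_d(\theta)|$. By looking at the jumps, we see that $|m_d|\leq2\Sigma(\mathcal D)$ for all $d\in\mathcal D$.

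\begin{lem}\label{tail}
If $\mathcal D\subset[J_0,\infty)$ with $J_0\geq1$, then $\big(\EE\,\Sigma(\mathcal D)^{200}\big)^{1/200}\ll\e^{-1}J_0^{-1/4}$.
\end{lem}

\begin{proof}
By dyadic decomposition, it suffices to treat $\mathcal D\subset[J_0,2J_0)$. The sum is affine between consecutive fractions of denominator less than $2J_0$. So $\Sigma(\mathcal D)$ is the largest absolute value of $O(J_0^2)$ one-sided limits. We have $|z_d|\ll d^{1/20}$ and $\varphi(d)\gg d^{19/20}$. By \eqref{moments}, each limit is a sum of $O(J_0)$ independent symmetric variables of $L^{200}$-norm $O(\e^{-1}J_0^{-9/10})$. By the inequalities of Khintchine and Minkowski, it has norm $O(\e^{-1}J_0^{-2/5})$. Taking the maximum costs a factor $O(J_0^{1/100})$.
\end{proof}

By Markov's inequality, $\PP\big(\e\,\Sigma(\{d>J\})>\e^{1/200}\big)\ll\e^4$. Since $\PP(\mathcal F_n)\asymp\e^3$,
\begin{equation}\label{fartail}
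\e\,\Sigma(\{d>J\})\leq\e^{1/200}\quad\mbox{for all but a proportion $o(1)$ of }\mathcal F_n.
\end{equation}

\subsection{Proof of (b) and (c)}
By Lemma \ref{tail}, there is an absolute constant $T\geq1$ such that $\e\,\Sigma(\{3\leq d\leq J\})\leq T$ with probability at least $\frac12$. This event is independent of $(m_1,m_2)$. Given $\mathcal R$, the probability that $\e m_1$ and $-\e m_2$ both lie in $[12T,14T]$ is bounded away from zero. By Lemma \ref{transfer} and \eqref{fartail}, a proportion at least $c$ of $\mathcal F_n$ satisfies these conditions together with $\e\,\Sigma(\{d>J\})\leq T$.

For such a pair and $0<\theta<\frac12$,
\[\e(m_1z_1+m_2z_2)=\e m_1(\tfrac12-\theta)+\e|m_2|\theta\in[6T,7T].\]
Hence $4T\leq\e Z\leq9T$ on $(0,\frac12)$, and Theorem \ref{thin} applies. \qed

\subsection{Proof of (a)}
Let $n\to\infty$ through even values, and choose $(f,g)$ uniformly in $\mathcal F_n$. Fix $J_0$. By Lemma \ref{transfer}, the numbers $\e\varphi(d)|m_d|$ and the signs of $m_d$ for $d\leq J_0$, together with the parities of $m_d$ for $3\leq d\leq J_0$, converge jointly in distribution. In the limit they are independent, the numbers are standard exponential variables, and the signs and parities are uniform. By Lemmas \ref{transfer} and \ref{tail} and by \eqref{fartail}, $\e\max_{d>J_0}|m_d|$ is small with probability close to $1$ when $J_0$ is large.

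It follows that, with probability $1-o(1)$, we have $m_1\neq m_k$ for all $k\geq2$, so that the pair is primitive. It also follows that, with probability $1-o(1)$, the top roots of $f$ and of $g$ are the roots of single cyclotomic polynomials $\Phi_{d_f}$ and $\Phi_{d_g}$. The limiting law of $d_f$, $d_g$ and the relevant parities may be computed in the independent model just described, and we work in that model.

If $d_f,d_g\geq3$, then case (i) of Theorem \ref{arithmetic} applies to $f$ or to $g$ with conditional probability $\frac34$.

Suppose that exactly one of the two indices, say $d_f$, is at least $3$, and condition on $d_g\in\{1,2\}$. If $4\mid d_f$, case (ii) applies. For odd $d\geq3$, the values $d_f=d$ and $d_f=2d$ are equally likely, since $\varphi(d)=\varphi(2d)$. Case (iii) applies to one of these two values, and for the other, case (i) applies with probability $\frac12$. So the conditional probability that Theorem \ref{arithmetic} applies is again at least $\frac34$.

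It remains to bound the probability that $\{d_f,d_g\}=\{1,2\}$. This requires $m_1$ and $m_2$ to have opposite signs. The variables $x=e^{-\e|m_1|}$ and $y=e^{-\e|m_2|}$ are uniform on $[0,1]$ in the limit. Each of $\Phi_3,\Phi_4,\Phi_6$ must have smaller multiplicity than the linear factor on its own side. Given $x$ and $y$, these three events are independent, and each has probability $1-(x^2+y^2)/2$. The probability in question is therefore at most
\[\frac12\int_0^1\!\!\int_0^1\Big(1-\frac{x^2+y^2}{2}\Big)^3dx\,dy=\frac4{21}.\]
The lower limit of the proportion of primitive pairs with arithmetic group is thus at least $\frac34\cdot\frac{17}{21}=\frac{17}{28}>\frac35$. \qed

\end{document}
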